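\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
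\newcommand{\End}{\operatorname{End}}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\op}{\mathrm{op}}

\begin{document}
\title{Global Tilting Bundles on Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi: Y \to X$ be a projective symplectic resolution of an affine variety. Kaledin proved that $Y$ has a tilting bundle \'etale locally on $X$, and globally when $X$ is conical. We show that $Y$ always has a global tilting bundle. In particular, every affine variety with a projective symplectic resolution has a noncommutative crepant resolution. Along the way we show that the local tilting bundles can be chosen compatibly over any quasi-projective base, for instance over a crepant partial resolution of a conical symplectic singularity. The proof constructs a canonical local class by quantization in characteristic $p$, carries it to characteristic zero one symplectic leaf at a time, and finishes with a patching argument modeled on Gabber's theorem on Brauer groups.
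\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the derived categories of symplectic resolutions that have no contracting $\C^*$-action.

\subsection{Motivation}

A tilting bundle $T$ on a resolution $Y$ of an affine variety identifies $D^b(\operatorname{Coh} Y)$ with the derived category of the algebra $\End(T)$. If the resolution is crepant, this algebra is a noncommutative crepant resolution in the sense of Van den Bergh \cite{VdB}. Bezrukavnikov and Kaledin constructed such bundles on symplectic resolutions of quotient singularities in \cite{BK04}, using quantization in positive characteristic.

The general result is due to Kaledin. For any projective symplectic resolution $\pi: Y \to X$, he proves in \cite[Theorem 1.4]{Kal08} that each point of $X$ has an \'etale neighborhood over which $Y$ has a tilting bundle. When $X$ is conical, the $\C^*$-action spreads this bundle over all of $Y$ \cite[Theorem 1.8]{Kal08}. Without such an action, he describes the passage to an \'etale neighborhood as ``seemingly, unavoidable'' \cite[Section 1]{Kal08}.

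Many symplectic resolutions are not conical, for example those that arise among multiplicative quiver varieties and character varieties. They appear even in the conical theory. By \cite{Mal}, each face of the Mori fan of a conical resolution gives a factorization $Y \to X' \to X$ through a crepant partial resolution, and an affine open subset of $X'$ is usually not a cone. Non-conical constructions are known for particular spaces, such as affine Schubert varieties of type A \cite{DK}. As far as we know, Kaledin's theorem has remained the best general statement.

\subsection{Outline of Results}

Our main theorem removes the \'etale neighborhood.

\begin{thm} \label{IntroMain}
Let $\pi: Y \to X$ be a projective symplectic resolution of an affine variety over $\C$. Then $Y$ has a tilting bundle $T$, and $\End(T)$ is a noncommutative crepant resolution of $X$.
\end{thm}

The main step is Theorem \ref{Compatible}, which holds over any quasi-projective base. It produces local tilting bundles that are locally isomorphic on overlaps, and whose Chern characters come from a single global class.

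The strategy resembles that of San Miguel Malaney's study of partial resolutions \cite{Mal}, which builds on work of Namikawa \cite{Na}. There a partial resolution, which is neither affine nor conical, is analyzed through its Poisson deformations and through transverse slices to symplectic leaves. Local data are constant along a leaf, and the global object is assembled from data on the slices that are invariant under monodromy. We work with rigid Azumaya algebras in place of first order deformations, and with all leaves in place of those of codimension two.

There are three difficulties. First, quantization in characteristic $p$ requires an exact symplectic form. Such forms exist only locally on $X$, so we must show that the outcome does not depend on the form. Second, lifting from characteristic $p$ only reaches the points of $X$ that have a reduction modulo $p$. We reach the others by moving along leaves. Third, bundles that are locally isomorphic need not glue.

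Several ingredients are due to others. The quantizations are those of Bezrukavnikov and Kaledin \cite{BK08}, normalized by an anti-involution as in Bogdanova and Vologodsky \cite{BV}. A canonical quantization of the category of sheaves, for a fixed restricted structure, is constructed in \cite{BKTV}. The use of a twistor deformation and of a kernel on its square to bound the bad parameters is Kaledin's \cite[Sections 2--3]{Kal08}, and we give a full proof of the version we need. The final patching follows Gabber \cite{Ga}. We do not use \cite[Proposition 1.24]{BK08}, which was corrected in \cite{BV}.

\subsection{Summary}

In Section \ref{Background} we recall the local structure of symplectic resolutions. In Section \ref{Pairs} we introduce a sheaf of rigid objects on $X$ and prove its descent properties. In Section \ref{Quant} we construct canonical sections of this sheaf in characteristic $p$, one for each integer $m$. In Section \ref{Twistor} we show that for most $m$ they generate the derived category. We return to characteristic zero in Section \ref{Zero}, and we prove Theorem \ref{IntroMain} in Section \ref{Main}.

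\subsection{Notation and Conventions}

A symplectic resolution is a projective birational map $\pi: Y \to X$ of complex quasi-projective varieties, with $X$ normal and $Y$ smooth and symplectic of dimension $2n$. We fix a $\pi$-very ample line bundle $L$ with $R^1\pi_*L = 0$. For an $X$-scheme $V$ we write $Y_V := Y \times_X V$, or $Y_R$ if $V = \Spec R$.

If $V$ is affine, a vector bundle $T$ on $Y_V$ is tilting if $\Ext^i(T,T) = 0$ for $i > 0$ and $R\Hom(T, G) \neq 0$ for every nonzero $G \in D^-_{\mathrm{coh}}(Y_V)$. In that case $R\Hom(T,-)$ is an equivalence onto the derived category of $\End(T)$, preserving bounded coherent complexes and perfect complexes (see \cite[Lemma 1.2]{Kal08}, \cite[Theorem 7.6]{HVdB}). We write $\add(T)$ for the category of summands of finite sums of copies of $T$.

The letter $k$ denotes $\overline{\mathbb{F}}_p$ for an odd prime $p$. A prime symbol on a $k$-scheme denotes its Frobenius twist.

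\section{Preliminaries and Background} \label{Background}

By Grauert--Riemenschneider vanishing, $R\pi_*\cO_Y = \cO_X$. We use the following results of \cite{Kal06}.
\begin{itemize}
\item The iterated singular loci of $X$ cut it into finitely many connected smooth strata. These are the symplectic leaves, and Hamiltonian vector fields span their tangent spaces (Theorem 2.3).
\item The symplectic form is exact on the formal neighborhood of each fiber (Corollary 2.8).
\item The map $\pi$ is semismall, so $\dim Y \times_X Y = 2n$ (Lemma 2.11).
\end{itemize}

\begin{lemma} \label{Fibers}
Let $x \in X$ be a closed point, with fiber $F$ and henselian local ring $R$.
\begin{enumerate}
\item The map $c_1: \Pic(Y_R) \to H^2(F, \Z)$ is an isomorphism.
\item There are an affine neighborhood $U$ of $x$ and a $1$-form $\eta$ on $Y_U$ such that $d\eta$ is symplectic.
\end{enumerate}
\end{lemma}

\begin{proof}
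The exponential sequence identifies $H^2(F, \Z)$ with the group of germs of analytic line bundles along $F$. A line bundle $M$ on $Y_R$ is trivial if and only if $\pi_*M$ is invertible and $\pi^*\pi_*M \cong M$. This can be checked analytically, so $c_1$ is injective. Conversely, an analytic line bundle algebraizes over $\hat{R}$, and Artin approximation gives a line bundle on $Y_R$ with the same restriction to $F$.

For (2), write the symplectic form as $d\hat{\eta}$ on the formal neighborhood of $F$. By the theorem on formal functions there is an algebraic form $\eta$, defined over a Zariski neighborhood of $x$, with $\eta \equiv \hat{\eta}$ modulo $\mathfrak{m}_x^2$. Then $d\eta$ is nondegenerate along $F$, and hence over a neighborhood of $x$.
\end{proof}

The next lemma is an \'etale form of Kaledin's product decomposition.

\begin{lemma} \label{Charts}
Let $x$ be a closed point of a leaf $S$. There are an \'etale neighborhood $U$ of $x$, a pointed variety $(N, o)$, a projective morphism $Y_N \to N$, and a smooth surjection $q: U \to N$ with geometrically irreducible fibers, such that
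$$Y_U \cong U \times_N Y_N \quad \text{and} \quad q^{-1}(o) = U \times_X S.$$
Moreover, the leaves of $U$ are preimages of subvarieties of $N$.
\end{lemma}

\begin{proof}
Choose functions $f_1, \dots, f_d$ near $x$ that restrict to coordinates on $S$ centered at $x$. Let $N$ be their zero locus, and let $o = x$. Near $x$ there are $\cO_X$-linear combinations $\xi_i$ of Hamiltonian vector fields with $\xi_i(f_j) = \delta_{ij}$, and these lift to $Y$. The formal flow $\exp(u_1\xi_1) \cdots \exp(u_d\xi_d)$ identifies the completion of $Y \to X$ over $x$ with that of $Y_N \times \A^d \to N \times \A^d$ over $(o,0)$. By Grothendieck's existence theorem and Artin approximation, the two morphisms become isomorphic over a common \'etale neighborhood $U$. Let $q$ be the projection to $N$.

After an \'etale base change on $N$, the map $q$ has a section through $x$. The connected components of the fibers that meet this section form an open set \cite[15.6.5]{EGA}, which we take as $U$. Iterated singular loci commute with smooth pullback, so the leaves of $U$ are preimages of strata of $N$. The stratum through $o$ is a point, since $\dim S = d$. Shrinking $N$ gives $q^{-1}(o) = U \times_X S$.
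\end{proof}

We call $q: U \to N$ a \emph{chart}, and $q^{-1}(o)$ its \emph{central fiber}. Finitely many central fibers cover $X$. In particular, the fibers of $\pi$ over closed points fall into finitely many isomorphism classes.

\section{Acyclic Pairs} \label{Pairs}

In this section $\pi: Y \to X$ is any projective morphism of excellent schemes with $R\pi_*\cO_Y = \cO_X$, and $r$ is a positive integer. All test schemes $V$ are Noetherian and flat over $X$.

\subsection{Rigidity}

\begin{df}
A \emph{pair} on $Y_V$ consists of an Azumaya algebra $\cA$ of degree $r$ and a right $\cA$-module $B$ that is locally free of rank one. Put $\cA_B := \sEnd_{\cA}(B)$. If $V$ is affine, the pair is \emph{acyclic} if $\cA$ and $\cA_B$ have no higher cohomology. We let $\cT$ be the \'etale sheafification of the presheaf of isomorphism classes of acyclic pairs.
\end{df}

Pairs are torsors under the smooth group $(GL_r \times GL_r)/\Gm$. The adjoint bundle is $(\cA \oplus \cA_B)/\cO$, and for an acyclic pair it has no higher cohomology.

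Any morphism of flat $X$-schemes is Tor-independent of $\pi$. By derived base change, pulling back along such a morphism preserves acyclicity, and so acts on sections of $\cT$. The same holds for restriction to the subschemes in the next lemma.

\begin{lemma} \label{Lift}
Let $V$ be excellent, and let $V_0 \subset V$ be locally cut out by a sequence that is regular on both $V$ and $Y_V$. At every geometric point of $V_0$, restriction is a bijection from germs of acyclic pairs over $V$ to germs of acyclic pairs over $V_0$.
\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of $V$ at the point, and let $I$ be the ideal of $V_0$. The sheaves $I^j\cO_{Y_R}/I^{j+1}\cO_{Y_R}$ are free on $Y_{R/I}$. The obstructions to lifting a pair or an isomorphism through these thickenings lie in $H^2$ and $H^1$ of the adjoint bundle, so they vanish. Grothendieck's existence theorem gives lifts over the $I$-adic completion of $R$. Approximation for the henselian pair $(R, I)$ \cite[Tag 0AH5]{Stacks} then gives lifts over $R$. A lift of an acyclic pair is acyclic by Nakayama's lemma.
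\end{proof}

\begin{lemma} \label{Descent}
Let $V$ be of finite type over an algebraically closed field, and let $q: V_1 \to V$ be a smooth surjection with geometrically irreducible fibers. Then $q^*: \cT(V) \to \cT(V_1)$ is a bijection.
\end{lemma}

\begin{proof}
A smooth surjection has \'etale local sections, so $q^*$ is injective. Let $a \in \cT(V_1)$, and let $\sigma_1, \sigma_2: V_2 \to V_1$ be two sections of $q$ over an \'etale $V$-scheme $V_2$. On $V_2 \times_V V_1$, the pullbacks of $\sigma_i^*a$ and $a$ agree along the graph of $\sigma_i$. By Lemma \ref{Lift} they agree on an open neighborhood $O_i$ of this graph.

Since the fibers are irreducible, $O_1 \cap O_2 \to V_2$ is a smooth surjection. Thus $\sigma_1^*a = \sigma_2^*a$, and these sections glue to some $b \in \cT(V)$. There is a local section through every closed point of $V_1$, so $q^*b = a$.
\end{proof}

\begin{cor} \label{Parallel}
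Let $\pi$ be a symplectic resolution, $V$ an \'etale $X$-scheme, and $S$ a leaf. The locus in $V \times_X S$ where two sections of $\cT(V)$ agree is open and closed.
\end{cor}

\begin{proof}
Take a chart of $V$ at a point over $S$. By Lemma \ref{Descent} both sections are pulled back from $N$. Hence they agree at a point of the central fiber if and only if their germs at $o$ agree.
\end{proof}

\begin{lemma} \label{Laurent}
Let $\Spec R$ be of finite type over $k$. The class of any acyclic pair on $Y_{R((h))}$ is the pullback of a unique section of $\cT$ over $\Spec R$.
\end{lemma}

\begin{proof}
The map $R \to R[[h]]$ is regular. By Popescu's theorem \cite[Tag 07GC]{Stacks}, $R[[h]]$ is a filtered colimit of smooth $R$-algebras $P$. We may assume each $P$ has an element, also called $h$, that maps to $h$.

The pair descends to some $P[1/h]$. By derived base change, its top nonzero higher cohomology module dies over $R((h))$. That module is finitely generated, so it dies after enlarging $P$. By descending induction we may assume that the pair over $P[1/h]$ is acyclic.

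The map $P \to R[[h]] \to R$ is a section of $\Spec P \to \Spec R$. Let $P^\circ \subset \Spec P$ be the open union of the connected components of fibers that meet this section. Every closed point of $\Spec R[[h]]$ lies on $\{h = 0\}$, so $\Spec R[[h]]$ maps into $P^\circ$. The map $P^\circ \setminus \{h = 0\} \to \Spec R$ is smooth with geometrically irreducible fibers. It is surjective because $R((h))$ is faithfully flat over $R$. Existence now follows from Lemma \ref{Descent}.

Two sections that agree over $R((h))$ agree over some $P[1/h]$. This is smooth and surjective over $R$, so they are equal.
\end{proof}

\subsection{Generation}

An acyclic pair \emph{generates at} $v \in V$ if, over the local ring at $v$, we have $R\Gamma(G) \neq 0$ for every nonzero $G \in D^-_{\mathrm{coh}}(\cA_B)$.

\begin{lemma} \label{Gen}
The locus where an acyclic pair generates is open, and its formation commutes with flat base change. In the setting of Lemma \ref{Lift}, if the restriction of a pair to $V_0$ generates at $v$, then so does the pair.
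\end{lemma}

\begin{proof}
Embed $Y_V$ in $\Proj^e_V$, and put $G_0 := \bigoplus_{j=0}^{e} \cA_B(-j)$. A complex $G$ with $R\Hom(G_0, G) = 0$ is zero. Let $\Lambda := \Gamma(\cA_B)$, and let $M \in D^-_{\mathrm{coh}}(\cA_B)$ be the cone of the map
$$\cA_B \otimes^L_{\Lambda} R\Gamma(G_0) \to G_0.$$
By acyclicity $R\Gamma(M) = 0$, so $M$ vanishes wherever the pair generates.

Conversely, suppose that $M$ has no cohomology in degrees $\geq -e$. Then $\Hom(G_0, M) = 0$, so $G_0$ is a summand of the source of this map. Thus $R\Gamma(G) = 0$ implies $R\Hom(G_0, G) = 0$, and the pair generates. The locus where it fails to generate is therefore the image of the supports of finitely many cohomology sheaves of $M$. This set is closed and commutes with flat base change.

For the last claim, a nonzero $G$ over the local ring has nonzero derived restriction to $V_0$. This restriction commutes with $R\Gamma$.
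\end{proof}

Thus generation at a point depends only on the germ of the corresponding section of $\cT$.

\section{Quantization} \label{Quant}

\subsection{Symmetric Quantizations}

Let $Z$ be a smooth variety over $k$ with a $1$-form $\eta$ such that $d\eta$ is symplectic, and let $\mathrm{Fr}: Z \to Z'$ be the Frobenius map. For a function $f$ with Hamiltonian vector field $H_f$, let $f' \in \cO_{Z'}$ be the function with $\mathrm{Fr}^*f' = f^p$, and put
\begin{equation} \label{Restricted}
f^{[p]} := H_f^{p-1}(\eta(H_f)) - \eta(H_f^{[p]}).
\end{equation}
A \emph{quantization} of $(Z, \eta)$ is a sheaf $\cO_h$ of $\cO_{Z'}[[h]]$-algebras, flat and complete in $h$, with $\cO_h/h = \mathrm{Fr}_*\cO_Z$. We require that lifts $\tilde{f}, \tilde{g}$ of functions $f, g$ satisfy
$$[\tilde{f}, \tilde{g}] \equiv h\{f, g\} \pmod{h^2}, \qquad \tilde{f}^p \equiv f' + h^{p-1}f^{[p]} \pmod{h^p}.$$
These are the Frobenius-constant quantizations of \cite{BK08}. Such a quantization is \emph{symmetric} if it is equipped with an $\cO_{Z'}$-linear anti-involution $\tau$ that sends $h$ to $-h$ and is the identity modulo $h$.

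Let $A_h$ be the Weyl algebra over $k[[h]]$ on $\dim Z$ generators, modulo the $p$-th powers of the generators. Put $A_0 := A_h/h$. Let $G$ be the automorphism group scheme of $A_h$, let $G^{\geq 1}$ be the subgroup acting trivially on $A_0$, and let $G_0 := G/G^{\geq 1}$.

\begin{thm}[{\cite{BK08}, see \cite[Sections 1--2]{BV}}] \label{BK}
The group $G^{\geq 1} = A_h^\times/k[[h]]^\times$ consists of inner automorphisms. The group $G_0$ is the stabilizer in $\operatorname{Aut}(A_0)$ of the standard class $[\eta_0] \in \Omega^1_{A_0}/dA_0$. Locally in the flat topology on $Z'$, the pair $(\mathrm{Fr}_*\cO_Z, [\eta])$ is isomorphic to $(A_0 \otimes \cO_{Z'}, [\eta_0])$, so it defines a $G_0$-torsor. Quantizations correspond to lifts of this torsor to $G$, by twisting $A_h$.
\end{thm}

The algebra $A_h[1/h]$ is a matrix algebra of size $p^{\dim Z/2}$. We will use two variants of the $G_0$-torsor.

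First, if $\Gm$ acts on $Z$ preserving $\eta$, then the torsor is $\Gm$-equivariant.

Second, the torsor exists when $Z$ is smooth over $\A^1$ and $\eta$ is a relative form, with the Frobenius twist taken over $\A^1$. Indeed, after pulling back to $Z$ we can locally identify $\mathrm{Fr}_*\cO_Z$ with $A_0 \otimes \cO$. Then $[\eta]$ gives a map from a reduced scheme to $\Omega^1_{A_0}/dA_0$. By Theorem \ref{BK} for the fibers over $\A^1$, all its points land in the orbit of $[\eta_0]$. The map therefore factors through this orbit, over which $\operatorname{Aut}(A_0)$ is faithfully flat.

\begin{lemma} \label{Symmetric}
Suppose that $H^i(Z', \mathrm{Fr}_*\cO_Z/\cO_{Z'}) = 0$ for $i = 1, 2$. Then $(Z, \eta)$ has a symmetric quantization, which is unique up to isomorphism. The same holds for families over $\A^1$. It also holds $\Gm$-equivariantly, if the invariant parts of these groups vanish.
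\end{lemma}

\begin{proof}
Let $\tau_0$ be the anti-involution of $A_h$ that fixes the generators and sends $h$ to $-h$. It acts on $G$ by conjugation, trivially on $G_0$. The $h$-adic filtration of $G^{\geq 1}$ has layers $A_0^\times/\Gm$ in degree $0$ and $A_0/k$ in each degree $j \geq 1$, and $\tau_0$ acts on the $j$-th layer by $(-1)^{j+1}$.

Each layer is commutative and killed by $p$, so it has no higher $\Z/2\Z$-cohomology. By successive approximation, the fixed subgroup $G^\tau$ surjects onto $G_0$, and the kernel has one layer $A_0/k$ for each odd $j$. For the same reason, every symmetric quantization is locally isomorphic to $(A_h, \tau_0)$. Hence symmetric quantizations correspond to lifts of the $G_0$-torsor to $G^\tau$.

The twist of $A_0/k$ by the torsor is $\mathrm{Fr}_*\cO_Z/\cO_{Z'}$. At each layer, a lift exists by the vanishing of $H^2$, and isomorphisms lift by the vanishing of $H^1$. For the equivariant statement we apply this argument on the stack $[Z'/\Gm]$.
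\end{proof}

\subsection{The Canonical Section}

In this subsection $\pi: Y \to X$ and $L$ denote reductions to $k$ of a symplectic resolution and its line bundle. We assume that $Y$ is smooth, that $R\pi_*\cO_Y = \cO_X$, and that Lemma \ref{Fibers}(2) holds at every point. We identify $Y' \to X'$ with $Y \to X$ as schemes, using the Frobenius automorphism of $k$. From now on $r := p^n$.

Let $U = \Spec R$ be open in $X$, and let $\eta$ be a $1$-form on $Y_U$ with $d\eta$ symplectic. Let $\cO_h$ be the symmetric quantization of $(Y_U, \eta)$. Since $H^1(\cO) = H^2(\cO) = 0$, the line bundle $L^m$ deforms to a locally free right $\cO_h$-module $B_h$, uniquely up to isomorphism. Both $\cO_h$ and $B_h$ algebraize to vector bundles on $Y_{R[[h]]}$. Inverting $h$, we obtain a pair $\mathbf{P}(\eta, m)$ on $Y_{R((h))}$. It is acyclic, because $\cO_h$ and $\sEnd_{\cO_h}(B_h)$ both reduce to $\mathrm{Fr}_*\cO$ modulo $h$.

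\begin{prop} \label{Canonical}
For each $m \geq 0$ there is a section $\bar{a}_m \in \cT(X)$ whose pullback to $R((h))$ is the class of $\mathbf{P}(\eta, m)$, for every $U$ and $\eta$ as above.
\end{prop}

\begin{proof}
By Lemma \ref{Laurent}, $\mathbf{P}(\eta, m)$ determines a section $a(\eta) \in \cT(U)$. This is compatible with shrinking $U$, by the uniqueness in Lemmas \ref{Laurent} and \ref{Symmetric}. It remains to show that $a(\eta_0) = a(\eta_1)$ for any two forms on $Y_U$.

Put $\eta_u := (1-u)\eta_0 + u\eta_1$. Let $\tilde{U} \subset U \times \A^1$ be the open set over which the relative form $d\eta_u$ is nondegenerate. It contains $U \times \{0, 1\}$. We carry out the construction in families over each affine open subset of $\tilde{U}$. By uniqueness, the resulting sections glue to a section of $\cT$ over the twist of $\tilde{U}$ relative to $\A^1$, which restricts to $a(\eta_i)$ at $u = i$.

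This twist is again an open subset of $U \times \A^1$ containing $U \times \{0, 1\}$. By Lemma \ref{Descent}, the section is pulled back from $U$. Thus $a(\eta_0) = a(\eta_1)$.
\end{proof}

We also need numerical information about $\bar{a}_m$. Let $x_1, \dots, x_{2n}$ be the Chern roots of $\Omega^1_Y$, and put
$$\vartheta_m := e^{mc_1(L)/p} \prod_{i=1}^{2n} \left(1 + e^{x_i/p} + \dots + e^{(p-1)x_i/p}\right).$$
This class makes sense in any characteristic. In characteristic $p$ it equals $\ch(\mathrm{Fr}_*L^m)$. Indeed, $\mathrm{Fr}^*\mathrm{Fr}_*L^m$ is filtered by $L^m$ tensored with the truncated symmetric powers of $\Omega^1_Y$, and $\mathrm{Fr}^*$ multiplies $\ch_j$ by $p^j$.

\begin{df}
A germ of a pair $(\cA, B)$ at a geometric point has \emph{type $m$} if
\begin{enumerate}
\item the germs $\cA$ and $\cA^{\op}$ are isomorphic, and
\item $\ch(\cA) - \vartheta_0$ and $\ch(B) - \vartheta_m$ have degree zero on every cycle in the fiber.
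\end{enumerate}
\end{df}

\begin{lemma} \label{Type}
The section $\bar{a}_m$ has type $m$ at every closed point.
\end{lemma}

\begin{proof}
The map $(\cA, B) \mapsto (\cA, \cA)$ sends $\bar{a}_m$ to $\bar{a}_0$. The anti-involution $\tau$ identifies the opposite of $\mathbf{P}(\eta, 0)$ with its pullback under $h \mapsto -h$. This automorphism of $R((h))$ is $R$-linear, so $\bar{a}_0 = \bar{a}_0^{\op}$ by Lemma \ref{Laurent}.

For (2), let $F$ be a closed fiber. The bundles $\cO_h$ and $B_h$ on $F \times \Spec k[[h]]$ specialize to $\mathrm{Fr}_*\cO$ and $\mathrm{Fr}_*L^m$. Degrees of Chern classes are constant in flat families and invariant under field extension, which gives the claim.
\end{proof}

\section{Twistor Deformations and Generation} \label{Twistor}

We show that $\bar{a}_m$ generates at a given point for all but a bounded number of $m$. The reason is that $\pi$ becomes an isomorphism after a deformation in the direction of $L$.

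\subsection{An Algebraic Twistor Family}

We work over $\C$ in this subsection. The following lemma is an algebraic form of the exact twistor deformation of \cite[Section 2.1]{Kal08}.

\begin{lemma} \label{Family}
Let $U$ and $\eta$ be as in Lemma \ref{Fibers}(2). There is a smooth variety $\cY$, projective over the affine variety $\cX := \Spec \Gamma(\cO_{\cY})$, with a smooth function $t$ and a line bundle $\cL$, such that:
\begin{enumerate}
\item The fiber of $(\cY, \cL)$ at $t = 0$ is $(Y_U, L)$, and $H^i(\cY, \cO) = 0$ for $i > 0$.
\item The map $\cY \to \cX$ is an isomorphism over $t \neq 0$.
\item The $\Gm$-torsor $\cZ := \Spec_{\cY} \bigoplus_{m \in \Z} \cL^m$ has an invariant $1$-form $\tilde{\eta}$ with $d\tilde{\eta}$ symplectic. This form takes the value $t$ on the Euler vector field, and it restricts to the pullback of $\eta$ on $\{t = 0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
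By a \emph{$t$-connection} on a line bundle with transition functions $g_{\alpha\beta}$ we mean a collection of local $1$-forms with $\eta_\alpha - \eta_\beta = t\, d\log g_{\alpha\beta}$. It is \emph{relative} if the forms are relative to $t$. Modulo $t$, the form $\eta$ is a relative $t$-connection on $L$.

\textbf{1} (\textit{Formal deformation}): Suppose we have a deformation $(Y_j, L_j)$ of $(Y_U, L)$ over $\C[t]/t^j$, with a relative $t$-connection lifting $\eta$. Lift the charts, the gluing maps and the forms $\eta_\alpha$ modulo $t^{j+1}$. The terms $t\, d\log g_{\alpha\beta}$ depend only on $L_j$. The failure of the gluing conditions is a $2$-cocycle of the complex
$$C := [T_{Y_U} \to \Omega^1_{Y_U}], \qquad v \mapsto \mathrm{Lie}_v\,\eta,$$
placed in degrees $0$ and $1$. Changing the lifts changes it by an arbitrary coboundary.

Let $C_1 := [T_{Y_U} \oplus \cO \to \Omega^1_{Y_U}]$, with differential
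$$(v, f) \mapsto \mathrm{Lie}_v\,\eta + df = \iota_v d\eta + d(\eta(v) + f).$$
This differential is surjective, and $\eta(v) + f$ identifies its kernel with $\cO$. Also $C_1/C = \cO$. Since $H^1(\cO) = H^2(\cO) = 0$, we get $\mathbb{H}^2(C) = 0$. Thus $Y_j$ and the forms extend, and then $L_j$ extends because $H^2(\cO) = 0$.

\textbf{2} (\textit{The generic fiber}): Choose closed embeddings $U \subset \A^e$ and $Y_U \subset \Proj^{e_1} \times \A^e$, the second given by sections of $L$. The coordinates and the sections lift, since $H^1(\cO) = H^1(L) = 0$. So the formal deformation algebraizes to a closed subscheme $\hat{\cY} \subset \Proj^{e_1}_\Sigma$, where $\Sigma := \C[z_1, \dots, z_e][[t]]$.

The $t$-connection shows that $t$ kills the Atiyah class of $\cO(1)$ relative to $\Sigma$. Hence $\cO(1)$ has degree zero on any curve in a fiber over $\Sigma[1/t]$, so $\hat{\cY}$ is finite over $\Sigma[1/t]$. The higher cohomology of each coherent sheaf on $\hat{\cY}$ is therefore killed by a power of $t$. In particular there is a $c$ such that $t^c$ kills $H^1(Y_j, \Omega^1_{\mathrm{rel}})$ for all $j$. Fix $j > c$.

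\textbf{3} (\textit{Approximation}): The homogeneous coordinate ring of $\hat{\cY}$ has no $t$-torsion. Take the first two matrices in a graded free resolution of it. By \cite[Tag 0AH5]{Stacks}, they are congruent modulo $t^j$ to two matrices with product zero, defined on an affine \'etale neighborhood of $\A^e \times \{0\}$ in $\A^{e+1}$. These define a projective scheme $\cY$ over that neighborhood, with $\cL := \cO(1)$, which agrees with $(Y_j, L_j)$ modulo $t^j$. All relations modulo $t$ lift, so $\cY$ is flat over $\A^1$ along $t = 0$.

From now on we freely invert functions congruent to $1$ modulo $t$. We may then assume that $t$ is smooth and that (1) holds.

Put $M := H^1(\cY, \Omega^1_{\mathrm{rel}})$. Then $M/t^jM$ embeds in $H^1(Y_j, \Omega^1_{\mathrm{rel}})$, so $t^cM \subset t^jM$. By Nakayama's lemma we may assume $t^cM = 0$. Let $\mathfrak{o} \in M$ be the obstruction to lifting the $t$-connection from $Y_j$ to $\cY$. The obstruction to lifting $\eta$ from $Y_U$ is then $t^{j-1}\mathfrak{o} = 0$. So $\cL$ has a relative $t$-connection lifting $\eta$. Since $H^1(\cY, \cO\, dt) = 0$, this lifts to an absolute $t$-connection.

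As in Step 2, $\cY$ is now affine over $t \neq 0$, which gives (2). For fiber coordinates $w_\alpha$ on $\cZ$, the forms $\eta_\alpha + t\, d\log w_\alpha$ glue to a form $\tilde{\eta}$. Along $t = 0$, the top power of $d\tilde{\eta}$ is a nonzero multiple of $(d\eta)^n \wedge dt \wedge d\log w_\alpha$. After shrinking once more we obtain (3).
\end{proof}

\subsection{Quantizing the Family}

Now reduce the data of Lemma \ref{Family} to $k$, with $p$ large enough that (1)--(3) persist.

\begin{lemma} \label{Moment}
There is a sheaf $\cQ$ of $\cO_{\cY'}[[h]]$-algebras, flat and complete in $h$, with $\cQ/h = \mathrm{Fr}_*\cO_{\cY}$, and a central lift $\hat{t}$ of $t$, such that
$$\hat{t}^p - h^{p-1}\hat{t} = t'.$$
For every $m \geq 0$, the quotient $\cQ/(\hat{t} + mh)$ is isomorphic to $\sEnd_{\cO_h}(B_h)$, where $\cO_h$ and $B_h$ are the sheaves that define $\mathbf{P}(\eta, m)$.
\end{lemma}

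\begin{proof}
The invariant part of $H^i(\cZ', \mathrm{Fr}_*\cO_{\cZ}/\cO_{\cZ'})$ is $H^i(\cY', \mathrm{Fr}_*\cO_{\cY}/\cO_{\cY'})$, which vanishes for $i > 0$. By Lemma \ref{Symmetric}, $(\cZ, \tilde{\eta})$ has an equivariant symmetric quantization. Its weight spaces $\cQ_m$ are sheaves on $\cY'$ that deform $\mathrm{Fr}_*\cL^m$. We put $\cQ := \cQ_0$.

Let $D$ be the derivation that acts on $\cQ_m$ by $m$. It is $\cO_{\cZ'}[[h]]$-linear, and $D^p = D$. With the conventions of \cite{BK08}, $H_t$ is minus the Euler vector field, and \eqref{Restricted} gives $t^{[p]} = t$.

For a local lift $\tilde{t}$ of $t$, the derivation $D + h^{-1}\ad\tilde{t}$ vanishes modulo $h$. It is inner, by Theorem \ref{BK} applied over the dual numbers. So locally on $\cY'$ there is a lift $\hat{t}$ with $\ad\hat{t} = -hD$. Taking the weight zero part and averaging, we may assume that $\hat{t} \in \cQ$ is fixed by $\tau$. It is then unique up to adding an element $c \in h^2\cO_{\cY'}[[h^2]]$.

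The element $\hat{t}^p - h^{p-1}\hat{t} - t'$ is central, has weight zero, is fixed by $\tau$, and vanishes modulo $h^p$. It therefore lies in $h^{p+1}\cO_{\cY'}[[h^2]]$. Adding $c$ to $\hat{t}$ changes it by $c^p - h^{p-1}c$, and this map is a bijection from $h^2\cO_{\cY'}[[h^2]]$ onto $h^{p+1}\cO_{\cY'}[[h^2]]$. So exactly one local choice of $\hat{t}$ satisfies the required equation, and these choices glue.

The quotient $\cQ/\hat{t}$ is an $h$-flat $\cO_{Y_U'}[[h]]$-algebra deforming $\mathrm{Fr}_*\cO_{Y_U}$, and it inherits $\tau$. For an invariant function $f$, the field $H_f$ is tangent to $\{t = 0\}$ and projects to the Hamiltonian field of $f|_{Y_U}$. Hence \eqref{Restricted} for $\tilde{\eta}$ restricts to \eqref{Restricted} for $\eta$. By uniqueness, $\cQ/\hat{t} \cong \cO_h$.

Likewise $\cQ_m/\cQ_m\hat{t}$ deforms $L^m$, so it is isomorphic to $B_h$. Left multiplication by $\hat{t}$ acts on it as $-mh$. The resulting map $\cQ/(\hat{t} + mh) \to \sEnd_{\cO_h}(B_h)$ is an isomorphism modulo $h$, and hence an isomorphism.
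\end{proof}

\subsection{Counting Bad Parameters}

\begin{prop} \label{Count}
Let $x \in X(\C)$. There are a constant $C$ and a model of $(\pi, L, x)$ over a finitely generated subring of $\C$ with the following property. For every $k$-point of this ring, $\bar{a}_m$ generates at the reduction of $x$ for all but at most $C$ values of $m \in \{0, \dots, p-1\}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{Family} to a neighborhood $U$ of $x$, and put $R := \Gamma(\cO_{\cY})$. Choose a closed embedding $\cX \times \cX \subset \A^b$ that sends $(x, x)$ to the origin, with coordinates $z = (z_1, \dots, z_b)$. Choose a closed embedding $\cY \times \cY \subset \Proj^a \times \A^b$ over it. We write $\Kos$ for Koszul complexes. Below, $O(p^{2n})$ denotes a bound whose constant depends only on these complex data.

\textbf{1} (\textit{The commutative estimate}): Take a resolution of $R$ by finite free $R \otimes R$-modules. Pull it back to $\cY \times \cY$ and augment it by $\cO_\Delta$ in degree $0$. Call the resulting complex $\cK_0$, and put $\cN_i := \mathcal{H}^{-i}(\cK_0)$. These sheaves do not depend on the resolution. They are supported on $\cY \times_{\cX} \cY$, and they vanish over $t \neq 0$. Hence they are supported on $Y_U \times_U Y_U$, which has dimension $2n$.

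For $i \leq 2a$, extend $\cN_i$ to a coherent sheaf on $\Proj^a \times \Proj^b$ with support of dimension at most $2n$. Choose the model so that these finitely many sheaves are flat over it, and so that the $\cN_i$ commute with reduction. We claim that, over $k$,
\begin{equation} \label{Estimate}
\dim \mathbb{H}^j(\cK_0 \otimes \cO(pl) \otimes \Kos(z^p)) = O(p^{2n}) \quad \text{for } j \geq -a, \ 1 \leq l \leq a+1.
\end{equation}

Only the $\cN_i$ with $i \leq 2a$ contribute. The complex $\Kos(z^p)$ extends to a complex on $\Proj^b$ whose terms are sums of $\cO(-pc)$ with $0 \leq c \leq b$, and which is exact away from the origin. Twisting it by $\cO(p(b+1))$ does not change the hypercohomology. It is therefore enough to bound the cohomology of the extensions of the $\cN_i$, twisted by $\cO(pl, p(b+1-c))$. For large $p$ these sheaves have no higher cohomology, uniformly over the model. Their spaces of sections have dimension $O(p^{2n})$, since the Hilbert polynomials have degree at most $2n$. We discard the remaining primes by inverting them in the model. This proves \eqref{Estimate}.

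\textbf{2} (\textit{The quantum kernel}): Let $\cQ^e$ be the $h$-adic completion of $\cQ \boxtimes \cQ^{\op}$, algebraized over $(R' \otimes R')[[h]]$. The algebra $\Gamma(\cQ)$ is a flat deformation of $R$. Resolve it by finite free $\Gamma(\cQ^e)$-modules, tensor with $\cQ^e$, and augment by $\Delta_*\cQ$. We get a complex $\cK$ of $h$-flat $\cQ^e$-modules with $\cK/h = \mathrm{Fr}_*\cK_0$. Put
$$C_l := R\Gamma(\cK \otimes \cO(l) \otimes \Kos(z')),$$
where $\cO(l)$ and $z'$ now live on the Frobenius twist. The cohomology groups of $C_l$ are finite over $k[[h]]$. By the projection formula, $C_l \otimes^L k$ is the complex in \eqref{Estimate}. Thus, with $K := k((h))$,
\begin{equation} \label{QEstimate}
\dim_K H^j(C_l)[1/h] = O(p^{2n}) \quad \text{for } j \geq -a, \ 1 \leq l \leq a+1.
\end{equation}

Now invert $h$ and complete the base at the $K$-point $(x, x)$. This does not change the groups in \eqref{QEstimate}. Since $t'$ lies in the maximal ideal, the equation of Lemma \ref{Moment} splits by Hensel's lemma. We obtain central idempotents $e_m$ of $\cQ^e$, for $0 \leq m < p$, corresponding to the roots $\hat{t} \otimes 1 \equiv -mh$. Also by Lemma \ref{Moment}, the geometric fibers of $\cQ^e$ over $(x, x)$ are products of matrix algebras of size $p^{2n}$. Call $m$ \emph{bad} if $e_m\cK$ has cohomology in some degree $\geq -a$.

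\textbf{3} (\textit{There are few bad values}): Let $m$ be bad, and let $-i$ be the top degree in which $e_m\cK$ has cohomology. The support of this cohomology sheaf contains a $\overline{K}$-point $y$ over $(x, x)$. Its fiber at $y$ is a nonzero module over a product of matrix algebras of size $p^{2n}$, so it has dimension at least $p^{2n}$.

Choose linear forms $s = (s_1, \dots, s_a)$ that cut out the image of $y$ in $\Proj^a$. The complex
$$e_m\cK \otimes \cO(a+1) \otimes \Kos(z') \otimes \Kos(s)$$
has cohomology supported at $y$, and its hypercohomology in degree $-i$ is that fiber. Filtering $\Kos(s)$ by degree gives
$$p^{2n} \leq \sum_{c=0}^{a} \binom{a}{c} \dim_K e_m H^{-i+c}(C_{a+1-c})[1/h].$$
We sum over all bad $m$ and apply \eqref{QEstimate}. The number of bad $m$ is then bounded independently of $p$.

\textbf{4} (\textit{The other values generate}): Suppose $m$ is not bad. Let $\hat{R}$ be the completion of $R'((h))$ at the $K$-point $x$. By Lemmas \ref{Gen} and \ref{Moment}, it suffices to show that $\cQ/(\hat{t} + mh)$ generates over $\hat{R}/t'$. Let $G$ be a bounded above coherent complex of modules over this algebra, with $R\Gamma(G) = 0$. We regard $G$ as a complex of $\cQ$-modules.

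Over the completed base, let $\rho: \cY' \times \cY' \to \cY' \times \cX'$ be the projection. For a complex $M$ of $\cQ^e$-modules, put
$$\Phi(M) := R\rho_*(M \otimes^L_{\cQ} \mathrm{pr}_2^*G).$$
The target of $\rho$ is flat over $\hat{R}$ through the second factor. So $\Phi(\cQ^e) = 0$, by flat base change and the projection formula. On the other hand, $\Phi(\Delta_*\cQ)$ is the pushforward of $G$ along a closed embedding, and $e_m$ acts on it as the identity.

Since $R\rho_*$ has cohomological dimension at most $a$, it follows that $\Phi(e_m\cK)$ is this pushforward of $G$. But $e_m\cK$ has cohomology only in degrees $< -a$. If $G$ were nonzero, $\Phi(e_m\cK)$ would vanish in the top degree of $G$, which is absurd. Thus $G = 0$.
\end{proof}

\section{Returning to Characteristic Zero} \label{Zero}

\begin{thm} \label{Compatible}
Let $\pi: Y \to X$ be a symplectic resolution of a quasi-projective variety. There are an \'etale cover of $X$ by affine varieties $V_i$, tilting bundles $E_i$ on $Y_{V_i}$, and a class $\xi \in K_0(Y)_{\Q}$, such that:
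\begin{enumerate}
\item The bundles $E_i$ and $E_j$ are isomorphic \'etale locally on $V_i \times_X V_j$.
\item The class $\ch(E_i) - \ch(\xi)$ has degree zero on every cycle in a closed fiber.
\end{enumerate}
\end{thm}

\begin{proof}
The proof has four steps.

\textbf{1} (\textit{Choice of $p$ and $m$}): Choose finitely many charts $q_j: U_j \to (N_j, o_j)$ whose central fibers $S_j$ cover $X$. Mark a closed point in each connected component of each $S_i \times_X S_j$. Also choose a point $u_j \in S_j$, with image $x_j \in X$.

Spread out these data over a finitely generated subring $A \subset \C$ that is smooth over $\Z$. We include the leaves, finitely many forms as in Lemma \ref{Fibers}(2), and the models of Proposition \ref{Count} for the points $x_j$. After localizing $A$, we may assume the following:
\begin{itemize}
\item The assumptions of Section \ref{Quant} hold in every fiber over $A$, and $X$, $Y$, $N_j$ and $Y_{N_j}$ are flat over $A$.
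\item Each $q_j$ is a smooth surjection with geometrically irreducible fibers.
\item The leaves are smooth over $A$, they stratify $X$ with the same closure relations as over $\C$, and the $S_j$ cover them.
\end{itemize}

Choose a $k$-point of $A$ with $p$ large. We require that the integral cohomology of the closed fibers of $\pi$ over $\C$ has no $p$-torsion. We also require that $p$ exceeds the sum of the constants in Proposition \ref{Count}. Then there is an $m$ such that $\bar{a} := \bar{a}_m$ generates at the reductions of all the $x_j$.

Let $W$ be the ring of Witt vectors of $k$. Lift the $k$-point to an injection $A \to W$, by choosing algebraically independent values for \'etale coordinates on $\Spec A$. Then embed $W$ in $\C$ over $A$. Call a complex point of a $W$-scheme \emph{integral} if it comes from a point with values in the ring of integers of a finite extension of $W[1/p]$.

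Let $y$ be an integral point of $X_W$. By Lemma \ref{Lift}, the germ of $\bar{a}$ at the reduction of $y$ lifts uniquely to $X_W$. This lift determines a germ $\tilde{a}(y)$ of $\cT$ at $y \in X(\C)$. It has type $m$: condition (1) follows from the uniqueness of lifts, and condition (2) follows by specializing cycles. By Lemma \ref{Gen}, $\tilde{a}(x_j)$ generates.

\textbf{2} (\textit{Moving along a leaf}): By Lemma \ref{Descent}, the restriction of $\bar{a}$ to $U_{j,k}$ is the pullback of a section $\bar{b}_j$ on $N_{j,k}$. By Lemma \ref{Lift}, there are an \'etale neighborhood $\tilde{N}_j$ of the reduction of $o_j$ in $N_{j,W}$ and a section $b_j \in \cT(\tilde{N}_j)$ that restricts to $\bar{b}_j$. The point $o_j$ lifts to $\tilde{N}_j$ by Hensel's lemma. Hence $\tilde{U}_j := U_j \times_{N_j} \tilde{N}_j$ contains $S_j$. The section $a_j := q_j^*b_j$ on $\tilde{U}_j$ restricts to $\bar{a}$ on the special fiber, so it agrees with $\tilde{a}$ at every integral point.

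For $x \in X(\C)$, let $a(x)$ be the germ of $a_j$ at any point of any $S_j$ over $x$. This is well defined. Indeed, $a_i$ and $a_j$ agree at the marked points of $S_i \times_X S_j$, which are integral. By Corollary \ref{Parallel} they agree on all of $S_i \times_X S_j$.

The germs $a(x)$ have three properties.
\begin{enumerate}
\item[(a)] For a section of $\cT$ over an \'etale $X$-scheme, the locus over a leaf where it agrees with $a$ is open and closed. This follows from Corollary \ref{Parallel}.
\item[(b)] If $y$ is an integral point of a leaf $S_W$, then $a(y) = \tilde{a}(y)$. This holds because $y$ lifts to an integral point of some $S_j$.
\item[(c)] Every $a(x)$ has type $m$ and generates. Indeed, this holds at $u_j$, and along $S_j$ the germs are all pulled back from the germ of $b_j$ at $o_j$. The fibers of $\pi$ over $S_j$ form a trivial family, so the numerical conditions are constant there too.
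\end{enumerate}

\textbf{3} (\textit{Passing between leaves}): We show that $a_j$ agrees with $a$ on a Zariski neighborhood of $S_j$ in $\tilde{U}_{j,\C}$. Let $S$ be a leaf, and let $Z$ be a connected component of $\tilde{U}_{j,\C} \times_X S$. Then $Z$ is the preimage of a subvariety of $\tilde{N}_{j,\C}$. So its closure either contains $S_j$ or is disjoint from it. We remove the closures of the second kind, and we assume that $Z$ is of the first kind.

The component $Z$ is defined over a finite extension of $W[1/p]$. Let $\overline{Z}$ be its closure in $\tilde{U}_j$ over the ring of integers of this extension. It contains the integral point $u_j$, so its special fiber is nonempty and has pure dimension $\dim S$. The boundary of $S_k$ has smaller dimension, so this special fiber meets the preimage of $S_k$. Since $S_W$ is smooth, $Z$ contains an integral point $y$ that lies over an integral point of $S_W$.

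At $y$ both $a_j$ and $a$ equal $\tilde{a}$, by Step 2 and (b). By (a) they agree on all of $Z$. Thus the restrictions of the $a_j$ to these neighborhoods agree on overlaps. They define a section $a \in \cT(X)$ over $\C$ with the germs $a(x)$.

\textbf{4} (\textit{Splitting}): Let $x$ be a closed point, with fiber $F$ and henselian local ring $R$. Let $(\cA, B)$ represent $a(x)$. The Brauer class of $\cA$ is killed by $r = p^n$, so it comes from $H^2(Y_R, \mu_r)$. By proper base change this group is $H^2(F, \Z/r\Z)$. It equals $H^2(F, \Z)/r$, because $H^3(F, \Z)$ has no $p$-torsion. By Lemma \ref{Fibers}(1) the class comes from a line bundle, so $\cA$ splits.

Let $E_0$ be a left $\cA$-module with $\cA = \sEnd(E_0)$. It is unique up to tensoring with a line bundle. Since $\cA \cong \cA^{\op}$, we have $E_0^\vee \cong E_0 \otimes M$ for a line bundle $M$. Thus $(\det E_0)^{-2} \cong M^r$. As $r$ is odd, $\det E_0$ is an $r$-th power, and we can twist $E_0$ so that its determinant is trivial. The group $\Pic(Y_R)$ has no $p$-torsion, so this determines $E_0$ up to isomorphism. In particular $E_0^\vee \cong E_0$ as vector bundles.

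Put $E := B \otimes_{\cA} E_0$, so that $\sEnd(E) = \cA_B$. Spread out the construction to an affine \'etale neighborhood of $x$, over which the pair represents $a$ and $\det E_0$ is trivial. There $E$ is tilting, by (c). The germ of $E$ at any point is determined by the germ of $a$, which proves (1).

Finally, $\ch(\cA) = \ch(E_0)^2$ and $\ch(B) = \ch(E)\ch(E_0)$. By (c), the class $\ch(E_0)$ is numerically equal on each fiber to the square root of $\vartheta_0$ with constant term $r$. So (2) holds for the class $\xi$ with $\ch(\xi) = \sqrt{\vartheta_0}\, e^{mc_1(L)/p}$.
\end{proof}

\section{Main Theorem} \label{Main}

Let $X$ be affine, and fix the data of Theorem \ref{Compatible}. We write $E$ for any of the local bundles $E_i$, or for its pullback.

Let $V$ be an affine scheme that is flat and of finite type over $X$. We let $\cP(V)$ be the category of vector bundles on $Y_V$ that lie in $\add(E)$ \'etale locally on $V$. We call $P \in \cP(V)$ a \emph{generator} if $\add(P) = \add(E)$ \'etale locally.

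A generator $P$ is a tilting bundle, by Lemma \ref{Gen} and flat descent. Put $\Lambda := \End(P)$. For $Q \in \cP(V)$, the $\Lambda$-module $\Hom(P, Q)$ is projective and $\Hom(P, Q) \otimes_\Lambda P \cong Q$, since both statements can be checked \'etale locally. So $\cP(V) = \add(P)$, and $K_0(\Lambda)$ is the Grothendieck group of perfect complexes on $Y_V$.

We need two theorems of Serre and Bass.

\begin{thm}[{\cite[Chapter IV, (2.5) and (3.5)]{Bass}}] \label{SerreBass}
Let $\Lambda$ be a finite algebra over a commutative Noetherian ring of dimension $d$. Let $Q$ be a finitely generated projective $\Lambda$-module such that $Q_{\mathfrak{m}}$ has $\Lambda_{\mathfrak{m}}^{d+1}$ as a summand, for every maximal ideal $\mathfrak{m}$. Then $Q$ has $\Lambda$ as a summand, and every finitely generated projective module stably isomorphic to $Q$ is isomorphic to $Q$.
\end{thm}

Fix a positive multiple $\xi_0$ of $\xi$ that comes from $K_0(Y)$.

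\begin{lemma} \label{Represent}
Suppose that $\cP(V)$ has a generator. For all large $e$, there is a unique object of $\cP(V)$ with class $e\xi_0$, up to isomorphism, and it is a generator.
\end{lemma}

\begin{proof}
Let $P$ be a generator, $\Lambda := \End(P)$, and $d := \dim V$. A simple $\Lambda$-module $M$ is finite dimensional, with dimension bounded independently of $M$. It corresponds to a bounded complex on $Y_V$ supported on a closed fiber. By Theorem \ref{Compatible}(2) and Riemann--Roch, $\chi(\xi, M) = \chi(E, M)$. This number is positive, because $E$ corresponds locally to a projective generator. Hence $\chi(e\xi_0, M) \geq (d+1)\dim M$ for all $M$, once $e$ is large.

Write $e\xi_0 = [Q] - [\Lambda^c]$ with $Q$ projective. Then $\dim \Hom(Q, M) \geq (c + d + 1)\dim M$ for every simple $M$. So each $Q_{\mathfrak{m}}$ surjects onto $\Lambda_{\mathfrak{m}}^{c+d+1}$ modulo the radical, and therefore has it as a summand. Applying Theorem \ref{SerreBass} repeatedly, we get $Q \cong \Lambda^c \oplus Q_1$.

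The module $Q_1$ has class $e\xi_0$, and it locally has $\Lambda^{d+1}$ as a summand. It is therefore a generator, and it is unique by Theorem \ref{SerreBass}.
\end{proof}

\begin{lemma} \label{Zariski}
If generators exist Zariski locally on $V$, then $\cP(V)$ has a generator.
\end{lemma}

\begin{proof}
Let $I$ be the set of functions $f$ on $V$ such that $\cP(V_f)$ has a generator. It is closed under multiplication by arbitrary functions. We show that it is closed under addition.

Let $f, g \in I$. Replacing $V$ by $V_{f+g}$, we may assume that $V = V_f \cup V_g$. For large $e$, Lemma \ref{Represent} gives generators of class $e\xi_0$ over $V_f$ and over $V_g$. By the uniqueness in that lemma they are isomorphic over $V_{fg}$, so they glue to a generator over $V$.

Thus $I$ is an ideal. By assumption it lies in no maximal ideal, so $1 \in I$.
\end{proof}

\begin{thm}[Main Theorem]
Let $\pi: Y \to X$ be a symplectic resolution of an affine variety. Then $Y$ has a tilting bundle $T$, and $\End(T)$ is a noncommutative crepant resolution of $X$.
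\end{thm}

\begin{proof}
Let $V \to X$ be an affine \'etale surjection over which the bundle $E$ exists. By \cite[Tag 02LH]{Stacks}, there is a finite locally free surjection $X_1 \to X$ that factors through $V$ Zariski locally on $X_1$. By Lemma \ref{Zariski}, $\cP(X_1)$ has a generator $P$. Let $T$ be the pushforward of $P$ along the finite flat map $Y_{X_1} \to Y$.

Over $V$, the bundle $P$ and the pullback of $E$ generate the same additive category. The pushforward of the pullback of $E$ is $E$ tensored with a faithful projective $\cO(V)$-module. Hence $\add(T) = \add(E)$ over $V$. So $T$ is a generator of $\cP(X)$, and in particular it is a tilting bundle.

The algebra $\Lambda := \End(T)$ has finite global dimension because $Y$ is smooth \cite[Theorem 7.6]{HVdB}. The bundle $\sEnd(T)$ is self-dual and has no higher cohomology, and the canonical bundle of $Y$ is trivial. By Grothendieck duality, $\Lambda$ is a maximal Cohen--Macaulay $\cO(X)$-module. In particular it is reflexive. It agrees with $\End((\pi_*T)^{\vee\vee})$ over the smooth locus of $X$, and hence everywhere. Thus $\Lambda$ is a noncommutative crepant resolution.
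\end{proof}

We end with the case of crepant partial resolutions.

\begin{cor}
Let $X$ be a conical affine symplectic singularity with a symplectic resolution, and let $X' \to X$ be any projective crepant partial resolution. Then every affine open subset of $X'$ has a noncommutative crepant resolution, and these can be chosen to be Morita equivalent on overlaps.
\end{cor}

\begin{proof}
By \cite[Sections 4 and 8]{Mal}, $X'$ is covered by a symplectic resolution $Y \to X'$. Apply Theorem \ref{Compatible} to this map. The proof of the main theorem gives a generator of $\cP(U)$ for each affine open $U \subset X'$. On an intersection of two such sets, the two generators lie in each other's additive closure, so their endomorphism algebras are Morita equivalent.
\end{proof}

\begin{rem}
The affineness of $X$ is used only in this section, through Theorem \ref{SerreBass} and the finite flat cover. When $X$ is not affine, we do not know whether the categories $\cP(U)$ are generated by a single vector bundle on $Y$.
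\end{rem}

\end{document}
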